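\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Av}{\operatorname{Av}}
\newcommand{\avg}{\operatorname*{avg}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Mant}{\operatorname{Mant}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Xwr}{X_{\mathrm{wr}}}
\newcommand{\Xnr}{X_{\mathrm{nr}}}
\newcommand{\sG}{\mathsf G}
\newcommand{\sT}{\mathsf T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\fs}{\mathfrak s}
\newcommand{\bF}{\breve F}

\begin{document}

\title[Semisimple parameters in depth zero]{Semisimple local Langlands parameters in depth zero: uniqueness and compatibility with Lusztig's parameters}
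\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be a $p$-adic field. We prove that a semisimple local Langlands correspondence for depth-zero representations which respects parabolic induction and stable conjugacy is determined by its values on non-singular supercuspidal representations. For unipotent representations it is determined by its values for tori. We then show that the Fargues--Scholze parameter of every unipotent representation is the semisimplification of the parameter given by Lusztig and Solleveld, up to the weakly unramified twist which their classification leaves open. As a corollary, discrete unipotent $L$-packets are stable. There is no restriction on the reductive group or on the residue field.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Formulation of the main result}
Let $F$ be a finite extension of $\mathbb Q_p$, with residue field $k$ of cardinality $q$, Weil group $W_F$ and inertia group $I_F$. Let $G$ be a connected reductive group over $F$ and $G^*$ its quasi-split inner form. Fargues and Scholze \cite{FS21} attach to each irreducible smooth representation $\pi$ of $G(F)$ a semisimple parameter $\varphi^{FS}_\pi:W_F\to{}^LG$. One would like to characterize this map by formal properties, and to compare it with the explicit parametrizations that were known before.

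Li \cite{Li22} did both for representations with a parahoric-fixed vector. He showed that six formal properties determine their parameters, once the values on the trivial characters of the groups $PGL_{1,D}$ are prescribed, and he deduced a conjecture of Haines \cite{Hai15}. The supercuspidal support of such a representation is a character of a minimal Levi subgroup, so his result does not reach any supercuspidal representation of an isotropic semisimple group.

More is known now. Cotner and Feng \cite{CF26} compute $\varphi^{FS}_\pi$ on inertia for Yu's supercuspidal representations. For \emph{non-singular} supercuspidal representations of depth zero the whole parameter agrees with that of DeBacker--Reeder and Kaletha (see \cite[Theorem 1.1.1]{Cot26}, and \cite{Fu26} for another proof in the regular case). For unitary and orthogonal groups there are comparisons with the endoscopic classification (see \cite{DHKZ26,SW26} and the references there). As far as we know, the image of Frobenius has not been determined in general for \emph{singular} supercuspidal representations. The basic examples are the unipotent ones, such as the thirteen of $E_8$. These are the subject of this paper.

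We write $\Theta_\pi$ for the character of $\pi$. Class functions $\Theta$ on $G(F)$ and $\Theta^*$ on $G^*(F)$ are said to \emph{match} if $\Theta(\gamma)=\Theta^*(\gamma^*)$ whenever $\gamma$ and $\gamma^*$ are stably conjugate, strongly regular and elliptic. Given a map $\pi\mapsto\varphi_\pi$ and a finite sum $\Theta=\sum c_\pi\Theta_\pi$, we put $\Theta_\varphi=\sum_{\varphi_\pi=\varphi}c_\pi\Theta_\pi$.

\bigskip
\noindent\textbf{Main Theorem.} {\it Let $\cC$ be either the class of all irreducible depth-zero representations, or the class of all irreducible unipotent representations, of connected reductive groups over $F$. Let $\pi\mapsto\varphi_\pi$ be a family of maps from $\cC$ to semisimple parameters with the following two properties.

\noindent\textup{(i)} If $\pi$ is a subquotient of $\Ind_M^G\rho$, then $\varphi_\pi$ is the composition of $\varphi_\rho$ with ${}^LM\hookrightarrow{}^LG$.

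\noindent\textup{(ii)} Let $\Theta$ and $\Theta^*$ be linear combinations of characters of essentially square-integrable members of $\cC$, on $G(F)$ and $G^*(F)$ respectively. If they match, then $\Theta_\varphi$ and $\Theta^*_\varphi$ match for every $\varphi$.

Then every essentially square-integrable $\pi\in\cC$ has the same parameter as some essentially square-integrable representation of $G^*(F)$ in $\cC$ whose supercuspidal support is non-singular. Moreover, the family is uniquely determined by its values on the non-singular supercuspidal members of $\cC$ for quasi-split groups. In the unipotent case these are just the weakly unramified characters of tori.}
\bigskip

Property (ii) is a stability condition. It takes the place of properties (ii)--(v) and (vii) of \cite{Li22}, and no input from division algebras is needed. For $\varphi^{FS}$ it is essentially a theorem of Hansen \cite{Han26}, which builds on \cite{HKW22,Fu25}. We include a proof in \S2.

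\bigskip
\noindent\textbf{Corollary A.} {\it On unipotent representations, $\pi\mapsto\varphi^{FS}_\pi$ is the only family which satisfies \textup{(i)} and \textup{(ii)} and is the usual correspondence for tori. On depth-zero representations, it is the only family which satisfies \textup{(i)} and \textup{(ii)} and takes its values on non-singular supercuspidal representations.}
\bigskip

Lusztig \cite{Lus95} classified the unipotent representations of simple adjoint groups that split over an unramified extension. Through \cite{FOS20,Sol23a,Sol23b} this has become a map $\pi\mapsto\lambda_\pi$ from the unipotent representations of any $G$ to parameters $W_F\times SL_2(\mathbb C)\to{}^LG$ trivial on $I_F$. Let $\lambda^{ss}(w)=\lambda(w,\operatorname{diag}(|w|^{1/2},|w|^{-1/2}))$. The next theorem extends Li's comparison to all unipotent representations.

\bigskip
\noindent\textbf{Theorem B.} {\it For every unipotent Bernstein component $\fs$ of $G(F)$ there is a weakly unramified character $z_\fs$ of $G(F)$ such that
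\[
\varphi^{FS}_\pi=z_\fs\,\lambda_\pi^{ss}\qquad\text{for all }\pi\in\fs .
\]
In particular, $\varphi_\pi^{FS}=\lambda_\pi^{ss}$ if $G$ is semisimple and simply connected.}
\bigskip

The map $\pi\mapsto\lambda_\pi$ is itself characterized only up to such twists \cite[Theorem 1]{Sol23b}. Theorem B singles out the normalization $\lambda'_\pi=z_\fs\lambda_\pi$, and with it the packets are stable. Let $d(\pi)$ be the formal degree, normalized as in \S3.3, and $e(G)$ the Kottwitz sign.

\bigskip
\noindent\textbf{Corollary C.} {\it For every discrete parameter $\lambda$ trivial on $I_F$, the distribution $S^G_\lambda=\sum_{\lambda'_\pi=\lambda}d(\pi)\Theta_\pi$ is stable, and it matches $e(G)S_\lambda^{G^*}$.}
\bigskip

For $SO_{2n+1}$ and large $p$, the stability of unipotent packets is due to M\oe glin and Waldspurger \cite{MW03}.

Two things are not proved here. Unlike the uniqueness theorem of \cite{Li22}, our results require $F$ to have characteristic zero, because \cite{HKW22} and the harmonic analysis we use do. Also, for singular depth-zero representations that are not unipotent, we characterize the parameter but give no formula for it.

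\subsection{Overview}
In \S2 we deduce from \cite{HKW22} that averaging over stable classes preserves virtual characters, up to a bounded denominator. In \S3 we use this integrality to prove that sums of Deligne--Lusztig functions are stable for every $p$. In \S4 we show that a stable combination of supercuspidal characters is orthogonal to all singular Deligne--Lusztig functions. The Main Theorem is proved in \S5. In \S6 we replace $q$ by a variable in the formal degrees and prove Theorem B and Corollary C.

\subsection{Conventions and notation}
We fix an isomorphism $\mathbb C\cong\overline{\mathbb Q}_\ell$. Parabolic induction and Jacquet modules are normalized. We write $\Gamma$ for the Galois group of $F$, $\Frob\in W_F$ for a geometric Frobenius, and $\bF$ for the completed maximal unramified extension. Inner forms come with a fixed inner twisting. The simply connected cover of $G_{der}$ is $G_{sc}$.

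For a point or facet $x$ of the reduced building, $G_{x,0}$ is the parahoric subgroup, $G_{x,0+}$ its pro-unipotent radical, and $\sG_x$ the connected reductive quotient. An irreducible $\pi$ has \emph{depth zero} if some $\pi^{G_{x,0+}}$ is non-zero. It is \emph{unipotent} if some $\pi^{G_{x,0+}}$ contains a unipotent representation of $\sG_x(k)$. The kernel of the Kottwitz homomorphism on $G(F)$ is $G(F)_1$. The group $\Xwr(G)=(Z(\widehat G)^{I_F})_{\Frob}$ of weakly unramified characters is the dual of $G(F)/G(F)_1$, and $\Xnr(G)$ is the subgroup of unramified characters. Finally, $\Phi_d$ is the $d$-th cyclotomic polynomial.

\section{Stability of Fargues--Scholze parameters}

\subsection{Elliptic characters}
Call $\gamma\in G(F)$ \emph{elliptic} if its centralizer $T$ is an elliptic maximal torus. Such an element has stable conjugates in every inner form $G'$ of $G$. Their conjugacy classes form a torsor under the finite group
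\[
\mathfrak D(T)=\operatorname{im}\big(X_*(T_{sc})_\Gamma\to X_*(T)_\Gamma\big)
\]
(see \cite{Kot86}). For a class function $\Theta$ on the elliptic set of $G(F)$, let $(\Av_{G'}\Theta)(\gamma')$ be the average of $\Theta$ over the classes stably conjugate to $\gamma'\in G'(F)$. Thus $\Theta$ and $\Theta^*$ match if and only if $\Av_{G^*}\Theta=\Theta^*$ and $\Av_G\Theta^*=\Theta$.

Let $\Lambda$ be the lattice obtained by evaluating the cocharacters of the split center of $G$ at a uniformizer. Then $G(F)/\Lambda$ has compact center, and every irreducible representation has an unramified twist trivial on $\Lambda$. Let $\cE(G)$ be the span of the restrictions to the elliptic set of the irreducible characters trivial on $\Lambda$. It is spanned by tempered characters and carries the elliptic inner product. For this product $\Av_{G'}$ has norm at most $1$ and adjoint $\Av_G$. We use the following standard facts \cite{Kaz86,Art93,SS97}.

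\begin{enumerate}
\item[(E1)] A combination of irreducible characters vanishes on the elliptic set if and only if it is a combination of properly induced characters.
\item[(E2)] On virtual characters the inner product is the Euler--Poincar\'e pairing. It is therefore integral, and representations with different supercuspidal supports are orthogonal.
\item[(E3)] A square-integrable character has norm $1$ and is orthogonal to all other tempered irreducible characters. Every tempered irreducible $\pi$ has $\langle\Theta_\pi,\Theta_\pi\rangle\le2^r$, where $r$ is the semisimple rank. (The bound follows from Arthur's formula in terms of $R$-groups.)
\item[(E4)] If a test function has trace zero on all properly induced representations, then its non-elliptic regular orbital integrals vanish, and the conjugates of its elliptic orbital integrals define an element of $\cE(G)$.
\end{enumerate}

\subsection{Averaging and Hecke operators}
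The following is a quantitative form of the argument of \cite{Fu25,Han26}.

\begin{prop}\label{integral}
There is an integer $N>0$, depending only on the absolute root system, with the following property. Let $G'$ be an inner form of $G$ and $\pi$ an irreducible representation of $G(F)$. Then $N\Av_{G'}\Theta_\pi$ is the restriction to the elliptic set of the character of a virtual representation $t(\pi)$ of $G'(F)$, all of whose constituents have Fargues--Scholze parameter $\varphi_\pi^{FS}$.
\end{prop}

\begin{proof}
We recall \cite[Theorem 6.5.2]{HKW22}. Let $H$ be connected reductive, $b\in B(H,\mu)$ basic, and $\pi$ an irreducible representation of $H_b(F)$. There is a virtual representation $\Mant_{b,\mu}(\pi)$ of $H(F)$ whose character at an elliptic $\gamma$ with centralizer $T$ is
\[
(-1)^{\langle2\rho,\mu\rangle}\sum_{\nu\in X_*(T)}\dim V_\mu[\nu]\;\Theta_\pi(\gamma_\nu).
\]
Here $V_\mu$ is the representation of $\widehat H$ of highest weight $\mu$, and $\gamma_\nu\in H_b(F)$ is the stable conjugate of $\gamma$ with invariant $\nu\in X_*(T)_\Gamma$. The constituents have parameter $\varphi^{FS}_\pi$, because Hecke operators commute with excursion operators \cite[\S6.6]{HKW22}.

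Take $H=G$, $b=1$, and let $V_\mu$ run over the simple factors of the Lie algebra of $\widehat G_{der}$. The operator $\Delta=\sum_\mu(\dim V_\mu-\Mant_{1,\mu})$ acts on elliptic characters by
\[
(\Delta\Theta)(\gamma)=\sum_{\alpha}\big(\Theta(\gamma)-\Theta(\gamma_{\alpha^\vee})\big),
\]
where $\alpha$ runs over the absolute roots. On a given stable class this is a convolution operator on a $\mathfrak D(T)$-torsor. Its eigenvalues are the numbers $\sum_\alpha(1-\kappa(\alpha^\vee))$, for the characters $\kappa$ of $\mathfrak D(T)$. Only $\kappa=1$ gives $0$, since the coroots generate $\mathfrak D(T)$. The exponent of $\mathfrak D(T)$ divides the order of the automorphism group of the root system. Hence there is a polynomial $P\in\mathbb Z[X]$, depending only on the root system, which vanishes at all non-zero eigenvalues and has $P(0)\ne0$. Then $P(\Delta)=P(0)\Av_G$.

Suppose that $Z(G)$ is connected. Then $G=G'_b$ for a basic $b$, and $b\in B(G',\mu)$ for some $\mu$ which is minuscule or central on each simple factor. The operator $\Mant_{b,\mu}\circ P(\Delta)$ acts on elliptic characters as $\pm P(0)\dim V_\mu\cdot\Av_{G'}$. The root system bounds $\dim V_\mu$, so the claim follows.

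In general, choose an embedding of $Z(G)$ in a torus $\tilde Z$ which is injective on $H^1(F,-)$ \cite[\S5.1]{Kal18}. Pushing out gives groups $\tilde G\supset G$ and $\tilde G'\supset G'$ with connected center, such that $\tilde G(F)=\tilde Z(F)G(F)$ and $\tilde G'(F)=\tilde Z(F)G'(F)$. Extend $\pi$ to $\tilde G(F)$, apply the previous case, and restrict to $G'(F)$. Restriction commutes with averaging, and it is compatible with parameters by \cite[Theorem I.9.6]{FS21}.
\end{proof}

\begin{cor}\label{FSstable}
The map $\pi\mapsto\varphi^{FS}_\pi$ satisfies \textup{(i)}, and it satisfies \textup{(ii)} for arbitrary linear combinations of irreducible characters.
\end{cor}

\begin{proof}
Property (i) is part of \cite[Theorem I.9.6]{FS21}. If $\Theta$ and $\Theta^*$ match, then $t(\Theta)-N\Theta^*$ vanishes on the elliptic set. By (E1) and (i), so does its $\varphi$-part $t(\Theta_\varphi)-N\Theta^*_\varphi$. Thus $\Av_{G^*}\Theta_\varphi=\Theta^*_\varphi$. In the same way $\Av_G\Theta^*_\varphi=\Theta_\varphi$.
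\end{proof}

\section{Stability of Deligne--Lusztig functions}

\subsection{Deligne--Lusztig functions}
In this section $T$ is an $F$-torus with a stable class of embeddings $j:T\to G$, whose images are elliptic maximal tori that are maximally split over $\bF$. This class transfers to every inner form. Sums and averages over $j$ are taken over the $G(F)$-conjugacy classes of embeddings, of which there are $|\mathfrak D(T)|$.

Let $S\subset T$ be the maximal unramified subtorus and $\sT$ its reduction, so that $T(F)_0=\sT(k)\times T(F)_{0+}$. Each $j$ determines a vertex $x$ of the building and realizes $\sT$ as an elliptic maximal torus of $\sG_x$ (see \cite{DeB06} and \cite[\S3.4]{Kal19}). For a character $\theta$ of $\sT(k)$, let $R_\sT\theta$ be the Deligne--Lusztig character of $\sG_x(k)$, with no sign inserted, and put
\[
a(\Theta_\pi;j,\theta)=\langle\pi^{G_{x,0+}},R_\sT\theta\rangle .
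\]

Extend $R_\sT\theta$ to $\Lambda G_{x,0}$ trivially on $\Lambda$, and then to $G(F)$ by zero. For elliptic $\gamma$ define the finite sum
\[
O_{j,\theta}(\gamma)=\sum_{y\in G(F)/\Lambda G_{x,0}}R_\sT\theta(y^{-1}\gamma y).
\]
Since $R_\sT\theta$ is a cuspidal class function, $a(\,\cdot\,;j,\theta)$ vanishes on properly induced characters. By (E4) and the Weyl integration formula, $O_{j,\theta}\in\cE(G)$ and
\[
a(\Theta;j,\theta)=\langle\Theta,O_{j,\theta}\rangle\qquad(\Theta\in\cE(G)).
\]

We view $\theta$ as a point $s_\theta$ of the torus dual to $\sT$. We call $\theta$ \emph{singular} if $\alpha^\vee(s_\theta)=1$ for some root $\alpha$ of $S$ in $G_{\bF}$. A depth-zero supercuspidal $\pi$ is \emph{non-singular} if $a(\Theta_\pi;j,\theta)\neq0$ for some $j$ and some non-singular $\theta$, as in \cite{Kal21}.

The cuspidal types occurring in one depth-zero Bernstein component are all associate \cite{MP96}, and Harish-Chandra induction preserves Lusztig series. This gives the following well-known fact (compare \cite{Lan18}), where $W$ is the absolute Weyl group.

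\begin{lem}\label{series}
For each Bernstein component $\fs$, there are at most $|W|$ characters $\theta$ such that $a(\Theta_\pi;j,\theta)\ne0$ for some $j$ and some $\pi\in\fs$. If $\fs$ is unipotent, only $\theta=1$ can occur. Otherwise $\theta=1$ does not occur.
\end{lem}

Call $s\in\sT(k)\subset T(F)$ \emph{generic} if its centralizer in $G$ is $T$. The non-generic elements lie in the kernels of finitely many non-trivial algebraic characters of $\sT$. Their proportion therefore tends to $0$ when $k$ is replaced by larger and larger extensions.

\begin{lem}\label{generic}
If $s$ is generic and $\Theta\in\cE(G)$, then
\[
\int_{T(F)_{0+}}\Theta(j(su))\,du=\sum_\theta\theta(s)\,a(\Theta;j,\theta),
\]
where $du$ has total mass one.
\end{lem}

\begin{proof}
Identify $T$ with $j(T)$ and let $\Theta=\Theta_\pi$. By \cite[(7.6.2)]{DL76}, the right side is the trace of $s$ on $\pi^{G_{x,0+}}$. This is the average of $\Theta_\pi$ over $sG_{x,0+}$. By the Schur--Zassenhaus theorem, the prime-to-$p$ part of any element of this coset is $G_{x,0+}$-conjugate to $s$. Hence the element is conjugate to $su$ with $u\in T(F)_{0+}$. All the $su$ are elliptic, and their Weyl discriminants have absolute value $1$. The integration formula now gives the result.
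\end{proof}

\subsection{The stability theorem}
The next lemma is a form of the Glauberman congruence, which is studied for Deligne--Lusztig characters in \cite{Dig99,Cot26}. Unramified base change of large prime degree is also a tool in \cite{CF26}.

\begin{lem}\label{congruence}
Let $\sT$ be a maximal torus of a connected reductive group $\sG$ over $k$. Let $m$ be a prime not dividing $p|\sG(k)|$, and $k_m/k$ the extension of degree $m$. Let $\theta_m$ be the Galois-invariant character of $\sT(k_m)$ extending $\theta$. Then $R_\sT\theta_m(g)\equiv R_\sT\theta(g)\pmod m$ for $g\in\sG(k)$.
\end{lem}

\begin{proof}
We have $|\sT(k_m)|\equiv|\sT(k)|\not\equiv0\pmod m$, so $\theta_m$ exists and is unique. Let $Y=\{h\in\sG:h^{-1}\mathrm{Fr}(h)\in\mathsf U\}$ be a Deligne--Lusztig variety for $\sT$. Let $Y_m\subset\sG^m$ be the variety defined by $\mathsf U^m$ for the Weil restriction of $\sG_{k_m}$. The cyclic shift $c$ acts on $Y_m$ with fixed locus $Y$. Writing $\mathcal L$ for Lefschetz numbers,
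\[
R_\sT\theta_m(g)=|\sT(k_m)|^{-1}\sum_{t\in\sT(k_m)}\theta_m(t)^{-1}\mathcal L((g,t),Y_m).
\]
The summands are constant on $c$-orbits, so only $t\in\sT(k)$ contributes modulo $m$. For such $t$,
\[
\mathcal L((g,t),Y_m)\equiv\mathcal L((g,t)c,Y_m)=\mathcal L((g,t),Y)\pmod m .
\]
The congruence holds because $c$ has order $m$ and commutes with $(g,t)$. The equality follows from the fixed point formula \cite[Theorem 3.2]{DL76}.
\end{proof}

For large $p$, results like the following are due to Kazhdan--Varshavsky \cite{KV06} and DeBacker--Reeder \cite{DR09}.

\begin{thm}\label{DLstable}
Let $G'$ be an inner form of $G$, possibly $G$ itself, and let $j':T\to G'$ belong to the given stable class. Then, for every $\theta$,
\begin{equation}\label{eq:stable}
\Av_G O_{j',\theta}=\avg_j O_{j,\theta}.
\end{equation}
Equivalently, $a(\Av_{G'}\Theta;j',\theta)=\avg_j a(\Theta;j,\theta)$ for all $\Theta\in\cE(G)$.
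\end{thm}

\begin{proof}
The two forms are equivalent by adjointness, since $\Av$ preserves the spaces $\cE$ by Proposition \ref{integral}. Let $F_m/F$ be unramified of large prime degree $m$. Every torus that we consider remains elliptic over $F_m$.

\smallskip
\textit{Step 1: the theorem holds over $F_m$.} In this step we work over $F_m$. Let $\pi$ be tempered, irreducible and trivial on $\Lambda$, and put
\[
e(\theta)=a(\Av_{G'}\Theta_\pi;j',\theta)-\avg_ja(\Theta_\pi;j,\theta).
\]
By Proposition \ref{integral} and (E3), $N\Av_{G'}\Theta_\pi$ is a virtual character of squared norm at most $N^22^r$. By (E2), at most $N^22^r$ of its Bernstein components are non-zero in $\cE(G')$. Lemma \ref{series} then shows that the support of $e$ has at most $|W|(N^22^r+1)$ elements. This bound is independent of $m$ and $\pi$.

On the other hand, Lemma \ref{generic} and the definition of $\Av$ give $\sum_\theta\theta(s)e(\theta)=0$ for all generic $s$. For a non-zero function on a finite abelian group, the sizes of its support and of the support of its Fourier transform have product at least the order of the group. The proportion of non-generic $s$ tends to $0$ as $m$ grows. Hence $e=0$ for large $m$.

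\smallskip
\textit{Step 2: descent to $F$.} Fix an elliptic $\gamma\in G(F)$. The group $\mathrm{Gal}(F_m/F)$ permutes the terms of the finite sum defining $O^{F_m}_{j,\theta_m}(\gamma)$ and preserves their values. By Lang's theorem, the fixed cosets are those in $G(F)/\Lambda G_{x,0}$. So Lemma \ref{congruence} gives
\[
O^{F_m}_{j,\theta_m}(\gamma)\equiv O_{j,\theta}(\gamma)\pmod m ,
\]
and the same holds for $G'$.

For large $m$, the groups $\mathfrak D$ attached to $T$ and to the centralizer of $\gamma$ have the same orders over $F$ and $F_m$, and these orders are prime to $m$. Restriction from $F$ to $F_m$ is then bijective on them. Thus both averages in \eqref{eq:stable}, evaluated at $\gamma$, run over the same index sets for the two fields. By Step 1, the difference of the two sides over $F$ is an algebraic number which is divisible by every large prime $m$. It is therefore zero.
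\end{proof}

\subsection{Formal degrees}
Normalize the Haar measure on $G(F)/\Lambda$ so that each $G_{x,0}$ has volume $|\sG_x(k)|_{p'}$. Let $\epsilon_G$ be $-1$ raised to the $F$-rank of $G_{der}$, so that $e(G)=\epsilon_G\epsilon_{G^*}$. Let $W_T$ be the absolute Weyl group of $T$, and put
\[
c_T^{-1}=|W_T(F)|\cdot[T(F):\Lambda T(F)_0]\cdot|\sT(k)|,\qquad
D_G=\epsilon_G\sum_Tc_T\sum_{j,\theta}O_{j,\theta},
\]
where $T$ runs over the stable classes of tori as in \S3.1. The first assertion below is a variant of formulas in \cite{Ree00,CO15}.

\begin{prop}\label{degree}
We have $D_G=\sum d(\pi)\Theta_\pi$, where $\pi$ runs over the square-integrable depth-zero representations of $G(F)/\Lambda$. Moreover, $D_G$ matches $e(G)D_{G^*}$.
\end{prop}

\begin{proof}
The second assertion follows from Theorem \ref{DLstable}, because $c_T$ and the number of $j$ are the same for $G$ and $G^*$. For the first, we pair both sides with an irreducible character $\Theta_\pi$. Both pairings vanish unless $\pi$ has depth zero.

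If $\pi$ has depth zero, apply the Plancherel formula to its Euler--Poincar\'e function \cite{SS97,MS10}. This gives
\[
\Big\langle\Theta_\pi,\sum_{\pi'}d(\pi')\Theta_{\pi'}\Big\rangle=\sum_J(-1)^{\dim J}\frac{\dim\pi^{G_{J,0+}}}{\operatorname{vol}(\operatorname{Stab}(J)/\Lambda)},
\]
where $J$ runs over the orbits of facets. Expand each dimension in Deligne--Lusztig characters by \cite[Proposition 7.5]{DL76}, and lift the maximal tori of $\sG_J$ to maximal unramified tori $S$ of $G$ \cite{DeB06}. Put $T=Z_G(S)$, and let $\mathcal A_S$ be the Frobenius-fixed part of the apartment of $S$ over $\bF$. The number $b_S=\sum_\theta\langle\pi^{G_{J,0+}},R_\sT\theta\rangle$ does not depend on $J\subset\mathcal A_S$, by transitivity of Deligne--Lusztig induction. The conjugacy class of $S$ therefore contributes
\[
\pm\frac{b_S}{|\sT(k)|}\sum_{J\subset\mathcal A_S\bmod N_G(S)(F)}\frac{(-1)^{\dim J}}{[N_G(S)(F)_J:\Lambda T(F)_0]} .
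\]
The inner sum is the orbifold Euler characteristic of a crystallographic group acting on $\mathcal A_S$. It vanishes unless $\mathcal A_S$ is a point. In that case $T$ is elliptic and the sign is $\epsilon_G$. Grouping the elliptic tori into stable classes gives $\langle\Theta_\pi,D_G\rangle$.
\end{proof}

Let $w_T$ be the action of Frobenius on $X_*(S\cap G_{der})\otimes\mathbb R$. For real $t>1$ put
\begin{equation}\label{eq:Dt}
D_{G,t}=\epsilon_G\sum_Tc_T\frac{\det(1-qw_T)}{\det(1-tw_T)}\sum_jO_{j,1},\qquad d_t(\pi)=\langle\Theta_\pi,D_{G,t}\rangle .
\end{equation}
By Lemma \ref{series}, $D_{G,t}$ is a combination of unipotent characters, and $D_{G,q}$ is the unipotent part of $D_G$. By Theorem \ref{DLstable}, $D_{G,t}$ matches $e(G)D_{G^*,t}$ \emph{for every $t$}.

\section{Stable combinations of supercuspidal characters}

We begin with a statement about Weyl groups. Let $W_a=Q\rtimes W$ be the affine Weyl group of a non-empty reduced root system with coroot lattice $Q$. Let $\sigma$ be a linear isometry of $Q\otimes\mathbb R$ of finite order which normalizes $W_a$. Call $w\in W_a\sigma$ \emph{elliptic} if it has a unique fixed point $x$. If $W_x$ is the stabilizer of $x$, the coset $W_xw$ is the type of a finite reductive group. For a unipotent character $\tau$ of that group, put $f_\tau(v)=\langle\tau,R_v(1)\rangle$ for $v\in W_xw$. When $\tau$ is cuspidal, $f_\tau$ is supported on elliptic elements.

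\begin{lem}\label{weyl}
Let $f$ be a function on $W_a\sigma$, supported on elliptic elements, such that

\noindent\textup{(a)} $f(\nu w)=f(w)$ for all translations $\nu\in Q$;

\noindent\textup{(b)} for each elliptic $w$ with fixed point $x$, the restriction of $f$ to $W_xw$ is a linear combination of the $f_\tau$ with $\tau$ cuspidal unipotent.

Then $f=0$.
\end{lem}

\begin{proof}
By (a), and by (b) at the origin, $f$ is invariant under $W_a$-conjugation. The functions $f_\tau$ are multiplicative on products. Fixing the other coordinates, we may therefore assume that $\sigma$ permutes the irreducible components transitively. If there are $n$ of them, passing to one component and $\sigma^n$ identifies the elliptic classes, the translations and the functions $f_\tau$. So we may assume that the root system is irreducible of rank $r$ and that $\sigma$ is a diagram automorphism.

It suffices to show that $f$ vanishes on $W\sigma$, where $f=\sum y_\tau f_\tau$. We use the lists of cuspidal unipotent characters and their degrees in \cite[\S\S13.7--13.9]{Car85}. If $\sG$ is semisimple of type $W\sigma$, the degree polynomial of a cuspidal $\tau$ is
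\begin{equation}\label{eq:deg}
\pm\frac{|\sG|_{p'}(t)}{|W|}\sum_{w\in W\sigma}\frac{f_\tau(w)}{\det(1-tw)} .
\end{equation}

\smallskip
\textit{Case 1: classical types.} There is at most one cuspidal unipotent $\tau$, and we may assume that there is one. The type is then one of
\begin{itemize}
\item ${}^2A_r$, with $r+1$ triangular;
\item $B_r$ or $C_r$, with $r=n(n+1)$;
\item $D_r$ with $r$ an even square, or ${}^2D_r$ with $r$ an odd square.
\end{itemize}
In each case $-1\in W\sigma$, so $(t+1)^r$ divides $|\sG|_{p'}(t)$. In each case the degree polynomial of $\tau$ is prime to $t+1$. Hence the sum in \eqref{eq:deg} has a pole of order $r$ at $t=-1$, which means that $f_\tau(-1)\ne0$.

Let $\alpha$ be the highest root. The composite of $-1$ with translation by $\alpha^\vee$ fixes $x=\alpha^\vee/2$. The roots which are integral at $x$ are $\pm\alpha$ and the roots orthogonal to $\alpha$. So the type at $x$ has a factor $A_1$, and has no cuspidal unipotent character. By (a) and (b) we get $f(-1)=0$, and therefore $y_\tau=0$.

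\smallskip
\textit{Case 2: exceptional types, including ${}^3D_4$.} The type at the fixed point of an elliptic element is obtained by deleting one $\sigma$-orbit from the affine diagram. Unless this orbit is a single special node, the result has a factor of untwisted type $A$ or is one of $B_4$, $D_8$, ${}^2D_5$. None of these has a cuspidal unipotent character.

Suppose that $w\in W\sigma$ and $f(w)\ne0$. By (a) and (b), every point of $(1-w)^{-1}Q$ is then conjugate to a $\sigma$-fixed special vertex of the alcove. Hence $\det(1-w)$ is at most the number of these vertices. That number is $3$ for $E_6$, $2$ for $E_7$, and $1$ otherwise. The table lists the classes satisfying this inequality by their characteristic polynomials \cite{Car72,Spr74}. It also gives the exponent $a$ such that $t^a$ divides the degree polynomials of all cuspidal unipotent characters, and the degree of the least common multiple $L$ of the listed polynomials.
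\[
\begin{array}{c|l|c|c|c}
\text{type}&\text{classes}&a&\deg L&2a+r\\\hline
G_2&\Phi_6&1&2&4\\
{}^3D_4&\Phi_{12},\ \Phi_6^2&3&8&10\\
F_4&\Phi_{12},\ \Phi_6^2&4&8&12\\
E_6&\Phi_3\Phi_{12},\ \Phi_9,\ \Phi_3\Phi_6^2&7&16&20\\
{}^2E_6&\Phi_6\Phi_{12},\ \Phi_{18},\ \Phi_6^3&7&16&20\\
E_7&\Phi_2\cdot\{\Phi_{18},\ \Phi_{14},\ \Phi_6\Phi_{12},\ \Phi_6\Phi_{10},\ \Phi_6^3\}&11&27&29\\
E_8&\text{the nine classes below}&16&62&40
\end{array}
\]

Put $g(t)=\sum_{w\in W\sigma}f(w)/\det(1-tw)$. By \eqref{eq:deg}, $g$ vanishes to order at least $a$ at $0$. Also $g(1/t)=t^rg(t)$. So $gL$ is a polynomial divisible by $t^a$, of degree at most $\deg L-a-r$. Outside $E_8$ this forces $g=0$. Comparing poles shows that the reciprocals of the listed polynomials are linearly independent, so $f=0$.

For $E_8$, the coefficients of $t^n$ in the reciprocals of the nine polynomials are as follows.
\[
\begin{array}{c|rrrrrrrrr}
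n&0&1&4&10&9&11&8&13&14\\\hline
\Phi_{15}&1&1&0&0&0&0&0&0&0\\
\Phi_{30}&1&-1&0&0&0&0&0&0&0\\
\Phi_{24}&1&0&1&0&0&0&0&0&0\\
\Phi_{20}&1&0&0&-1&0&0&0&0&0\\
\Phi_6\Phi_{18}&1&1&0&-1&-1&0&0&0&0\\
\Phi_{10}^2&1&2&0&3&0&6&0&0&0\\
\Phi_{12}^2&1&0&1&-2&0&0&-4&0&6\\
\Phi_6^2\Phi_{12}&1&2&-3&-2&2&-4&4&4&6\\
\Phi_6^4&1&4&-15&-70&20&-120&60&120&210
\end{array}
\]
This matrix is block triangular, and its diagonal blocks have determinants $-2,1,-1,-1,6,960$. It is therefore invertible. Since $g=O(t^{16})$, we again get $f=0$.
\end{proof}

\begin{prop}\label{vanish}
Let $G$ be quasi-split. Let $Y\in\cE(G)$ be a linear combination of depth-zero supercuspidal characters with $\Av_GY=Y$. Then $a(Y;j,\theta)=0$ whenever $\theta$ is singular.
\end{prop}

\begin{proof}
Let $\mathcal A$ be the apartment over $\bF$ of a maximal unramified torus containing a maximal $F$-split torus. Let $W_a$ be its affine Weyl group and $\sigma$ the Frobenius. For elliptic $w\in W_a\sigma$, choose $g\in G_{sc}(\bF)$ such that $g^{-1}\sigma(g)$ represents $w\sigma^{-1}$. Conjugation by $g$ gives an embedding $j_w$ as in \S3.1, and every embedding arises in this way. The source of $j_w$ depends only on the linear part of $w$, and $j_w$ and $j_{\nu w}$ are stably conjugate for translations $\nu\in W_a$. By Theorem \ref{DLstable},
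\begin{equation}\label{eq:transl}
a(Y;j_{\nu w},\theta)=a(Y;j_w,\theta).
\end{equation}

Since $G$ is quasi-split, there is a $\sigma$-fixed special vertex $x_0\in\mathcal A$ such that every non-divisible root over $\bF$ is a root of $\sG_{x_0}$. (For a ramified odd unitary factor, take the special vertex of odd orthogonal type.) By \eqref{eq:transl} we may assume that $j=j_{w_0}$, where $w_0$ fixes $x_0$.

Let $s=s_\theta$, and let $W_s\subset W_a$ be generated by the reflections in those affine roots whose gradient $\alpha$ satisfies $\alpha^\vee(s)=1$. If $(2\alpha)^\vee(s)=1$, then $\alpha^\vee(s)=1$. Hence $W_s$ is a non-trivial affine Weyl group, and $x_0$ is special for it. It is normalized by $w_0$. Every element of $W_sw_0$ acts on $s$ as $w_0$ does, so $s$ defines a character $\theta$ of each of the corresponding tori.

Put $f(w)=a(Y;j_w,\theta)$ for elliptic $w\in W_sw_0$. We apply Lemma \ref{weyl} to $(W_s,w_0)$, acting on the quotient of $\mathcal A$ by the directions fixed by $W_s$. Condition (a) is \eqref{eq:transl}.

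For (b), let $x$ be the fixed point of $w$. The stabilizer of $x$ in $W_s$ is the Weyl group of the connected centralizer $\mathsf C$ of $s$ in the dual of the reductive quotient at the vertex of $j_w$. The invariants of $Y$ at this vertex are a combination of cuspidal characters $\chi$ \cite{MP96}. By the Jordan decomposition \cite{Lus88}, each function $v\mapsto\langle\chi,R_v(s)\rangle$ is either zero or, up to a constant sign, a sum of functions $f_\tau$ for unipotent characters $\tau$ of $\mathsf C$. These $\tau$ are cuspidal \cite[Theorem 3.2.22]{GM20}. So (b) holds, and $f=0$.
\end{proof}

\section{Proof of the Main Theorem}

Let $\varphi$ and $\varphi'$ be two families satisfying (i) and (ii), possibly equal. Let $\pi\in\cC$ be essentially square-integrable. We will find an essentially square-integrable $\pi^*\in\cC$ of $G^*(F)$, with non-singular supercuspidal support, such that
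\begin{equation}\label{eq:partner}
\varphi_\pi=\varphi_{\pi^*}\quad\text{and}\quad\varphi'_\pi=\varphi'_{\pi^*}.
\end{equation}

\subsection{Passing to the quasi-split inner form}
Choose $\chi\in\Xnr(G)=\Xnr(G^*)$ such that $\pi\chi^{-1}$ is trivial on $\Lambda$. By Proposition \ref{degree}, $\chi D_G$ matches $e(G)\chi D_{G^*}$. In the unipotent case we use $D_{G,q}$ and $D_{G^*,q}$ instead.

Apply (ii) first for $\varphi$ and then for $\varphi'$. We obtain matching functions $\Theta$ and $e(G)\Theta^*$. Here $\Theta$ and $\Theta^*$ are combinations, with positive coefficients, of essentially square-integrable characters having the same pair of parameters as $\pi$. Since $\pi$ occurs in $\Theta$, (E3) shows that $\Theta$ is non-zero on the elliptic set. Hence $\Theta^*\ne0$.

The function $\Theta^*$ is stable on the elliptic set. By Arthur's theorem \cite[Theorem 6.1]{Art96}, a combination of elliptic tempered characters with this property is a stable distribution.

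\subsection{Passing to a Levi subgroup}
Let $M\subset G^*$ be minimal among the standard Levi subgroups for which the Jacquet module $r_M\Theta^*$ is non-zero. The coefficients are positive, so there is no cancellation, and $r_M\Theta^*$ is a positive combination of supercuspidal members of $\cC$. It is stable, because Jacquet modules preserve stability \cite[Lemma 2.3]{Hir04}.

Let $Y$ be a non-zero isotypic part of $r_M\Theta^*$ for the central lattice of $M$, twisted by an unramified character so as to be trivial on that lattice. It is again stable and positive. By Proposition \ref{degree} we have $\langle Y,D_M\rangle>0$, so $a(Y;j,\theta)\ne0$ for some $(j,\theta)$. By Proposition \ref{vanish}, $\theta$ is non-singular. Thus some constituent $\pi^*$ of $\Theta^*$ has non-singular supercuspidal support, and it satisfies \eqref{eq:partner}.

\subsection{Conclusion of proof}
Taking $\varphi'=\varphi$ gives the first assertion. Suppose now that $\varphi$ and $\varphi'$ agree on the non-singular supercuspidal members of $\cC$ for quasi-split groups. Then $\varphi_{\pi^*}=\varphi'_{\pi^*}$ by (i). By \eqref{eq:partner}, the two families agree on all essentially square-integrable representations, and in particular on all supercuspidal ones. By (i) they agree on $\cC$.

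In the unipotent case $\theta=1$ by Lemma \ref{series}. The trivial character is non-singular only when $M$ is a torus. This proves the Main Theorem. Corollary A follows from it and Corollary \ref{FSstable}. \qed

\begin{rmk}
For $G=PGL_{1,D}$, the trivial character matches the Steinberg character of $PGL_n$ up to sign. So (ii) forces the values which have to be prescribed in \cite{Li22}.
\end{rmk}

\section{The compatibility with Lusztig's parameters}

\subsection{Review of the unipotent correspondence}
A parameter is \emph{unramified} if it is trivial on $I_F$. We normalize $\pi\mapsto\lambda_\pi$ so that it agrees with $\varphi^{FS}$ for tori, and we use the following results.

\smallskip
\noindent(L1) \cite[Theorem 1]{Sol23b} The map $\pi\mapsto\lambda_\pi$ is $\Xwr(G)$-equivariant. It is compatible with products, with Weil restriction and with $G_{sc}\to G$, and $\pi\mapsto\lambda_\pi^{ss}$ satisfies (i). The representation $\pi$ is tempered if and only if $\lambda_\pi$ is bounded, and essentially square-integrable if and only if $\lambda_\pi$ is discrete.

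\smallskip
\noindent(L2) \cite{FOS22}, \cite[Theorem 1(l)]{Sol23b} The Plancherel density is given by the formula of Hiraga, Ichino and Ikeda. In particular, let $M$ be a maximal Levi subgroup of $L$ and $\rho$ a unipotent supercuspidal representation of $M(F)$. As a function of $\chi\in\Xnr(M)$, Harish-Chandra's function $\mu^L(\rho\chi)$ is a non-zero multiple of the $\gamma$-factor at $0$ of $\chi\lambda_\rho$ acting on $\operatorname{Lie}\widehat L/\operatorname{Lie}\widehat M$.

\smallskip
\noindent(L3) Let $G$ be absolutely simple and simply connected. For a discrete unramified $\lambda$, let $\gamma_\lambda(t)$ be its adjoint $\gamma$-factor as a rational function of $q=t$, multiplied by the fixed power of $t$ which accounts for our Haar measure. If $\pi$ is unipotent and square-integrable, then $d_t(\pi)$ is a non-zero multiple of $\gamma_{\lambda_\pi}(t)$ \cite{Opd16,FOS22}. If $\pi$ is supercuspidal, then $\lambda_\pi$ is the only discrete unramified parameter with this property \cite[Theorem 1]{FOS20}.

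\smallskip
In these references the formal degree is made into a rational function by varying $q$ in the Hecke algebras. The multiplicities of parahoric types in a discrete series, and hence the integers $a(\Theta_\pi;j,1)$, are constant under this deformation \cite{Ree00,OS10}. So that rational function is the $d_t(\pi)$ of \eqref{eq:Dt}. For ramified $G$, both statements are transported from the companion group of \cite{Sol23b}. It has the same unipotent Hecke algebras and unramified parameters, and the same $\gamma$-factors up to a fixed power of $q$.

\smallskip
\noindent(L4) \cite[\S1]{Lus95}, \cite{Sol23a,Sol23b} Let $\rho$ be a unipotent supercuspidal representation of a Levi subgroup $M$ of $G$. It is compactly induced from the stabilizer $K\subset M(F)$ of a vertex. Let $K_0\subset K$ be the parahoric subgroup. The Hecke algebra of the associated type of $G$ is an extension of the Iwahori--Hecke algebra of an affine Weyl group, with all parameters greater than $1$. The translation lattice of this group is
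\[
X=(K\cap G(F)_1)/K_0 .
\]
The reflections with a given direction generate an infinite dihedral group, which plays the same role for a Levi subgroup $L$ in which $M$ is maximal. The products $h_L$ of the two simple reflections of these dihedral groups generate $X$.

\smallskip
We also use the standard fact that a parameter which is bounded modulo the center is determined, among such parameters, by its semisimplification.

\begin{lem}\label{discrete}
If $\pi$ is unipotent and essentially square-integrable, then $\varphi^{FS}_\pi=\lambda^{ss}$ for a discrete unramified $\lambda$.
\end{lem}

\begin{proof}
By the Main Theorem, $\varphi^{FS}_\pi=\varphi^{FS}_{\pi^*}$ for an essentially square-integrable $\pi^*$ whose supercuspidal support is a weakly unramified character of a torus. By (i) and (L1), $\varphi^{FS}_{\pi^*}=\lambda^{ss}_{\pi^*}$ and $\lambda_{\pi^*}$ is discrete.
\end{proof}

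Let $\mathrm P(G)$ be the following statement: for every unipotent supercuspidal $\pi$ of $G(F)$ there is $z\in\Xwr(G)$ with $\varphi^{FS}_\pi=z\lambda_\pi^{ss}$.

\subsection{Non-supercuspidal representations}
The statement $\mathrm P(M)$ for a Levi subgroup $M$ allows a twist by a character of $M(F)$. We must show that this twist comes from $G(F)$. For $M$, $L$, $\rho$ as in (L2), put
\[
\Pi_L(\rho)=\{\chi\in\Xnr(M):\Ind_M^L(\rho\chi)\text{ has an essentially square-integrable subquotient}\}.
\]

\begin{lem}\label{pole}
If $\lambda^{ss}_{\rho\chi}$, viewed as a parameter of $L$, is the semisimplification of a discrete unramified parameter, then $\chi\in\Pi_L(\rho)$.
\end{lem}

\begin{proof}
Let $c=\lambda^{ss}_{\rho\chi}(\Frob)$. For a representation $V$, let $n(V)$ be the multiplicity of the eigenvalue $q$ of $c$ on $V^{I_F}$, minus that of the eigenvalue $1$. Suppose that $c$ comes from a discrete unramified parameter of a group $H$. Decomposing under $SL_2$ shows that $-n(\operatorname{Lie}\widehat H)$ is the dimension of the centralizer of this parameter, which is $\dim Z(\widehat H)^\Gamma$. This applies to both $M$ and $L$, so $n(V)=1$ for $V=\operatorname{Lie}\widehat L/\operatorname{Lie}\widehat M$.

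By (L2), up to a constant and a monomial in $\chi'$,
\[
\mu^L(\rho\chi\chi')=\frac{\det(1-\chi'c\mid V^{I_F})}{\det(1-q^{-1}\chi'c\mid V^{I_F})}.
\]
This has a pole of order $n(V)=1$ at $\chi'=1$. At a pole of $\mu^L$ the induced representation has an essentially square-integrable subquotient \cite{Sil80}.
\end{proof}

\begin{prop}\label{levi}
Let $M$ be a Levi subgroup of $G$ for which $\mathrm P(M)$ holds. Then Theorem B holds for every unipotent Bernstein component of $G(F)$ with supercuspidal support on $M$.
\end{prop}

\begin{proof}
Let $\rho$ be a unipotent supercuspidal representation of $M(F)$, and write $\varphi^{FS}_\rho=z\lambda^{ss}_\rho$ with $z\in\Xwr(M)$. Both correspondences respect unramified twists, so
\begin{equation}\label{eq:twist}
\varphi^{FS}_{\rho\chi}=\lambda^{ss}_{\rho z\chi}\qquad(\chi\in\Xnr(M)).
\end{equation}
Let $M$ be maximal in a Levi subgroup $L$, and let $\chi\in\Pi_L(\rho)$. By Lemma \ref{discrete} and (i), the parameter \eqref{eq:twist} is the semisimplification of a discrete unramified parameter of $L$. Lemma \ref{pole}, applied to $\rho z$, gives
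\[
\Pi_L(\rho)\subset\Pi_L(\rho z).
\]

We use the notation of (L4). The representation $\rho z$ depends only on $z|_K$. The group $K/K_0$ embeds in $M(F)/M(F)_1$. Its torsion subgroup embeds in $G(F)/G(F)_1$, because $X$ is torsion-free. So $z$ agrees on $K$ with a product $z_1\chi_0$, where $z_1\in\Xwr(G)$ and $\chi_0\in\Xnr(M)$. Twisting by $z_1$ does not change $\Pi_L$. Hence $\chi_0\Pi_L(\rho)\subset\Pi_L(\rho)$.

Now let $L$ be one of the Levi subgroups in (L4), and let $q_1,q_2>1$ be the parameters of its dihedral Hecke algebra. The square-integrable simple modules of this algebra are the Steinberg character and, if $q_1\neq q_2$, one further character. Therefore the set $E=\{\chi(h_L):\chi\in\Pi_L(\rho)\}$ consists of
\[
u(q_1q_2)^{\pm1/2}\quad\text{and, if }q_1\ne q_2,\quad-u(q_1/q_2)^{\pm1/2},
\]
for a constant $u\in\mathbb C^\times$. This finite set has a unique element of largest absolute value, and it is stable under multiplication by $\chi_0(h_L)$. So $\chi_0(h_L)=1$.

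It follows that $z$ is trivial on $X$. Thus $z|_K$ extends to some $z_\fs\in\Xwr(G)$, and $\rho z\cong\rho z_\fs$. Now \eqref{eq:twist}, (i) and (L1) give $\varphi^{FS}_\pi=z_\fs\lambda_\pi^{ss}$ for all $\pi$ in the component of $(M,\rho)$.
\end{proof}

\subsection{Supercuspidal representations}

\begin{lem}\label{reduce}
Write $G_{sc}=\prod_i\operatorname{Res}_{E_i/F}G_i$ with $G_i$ absolutely simple. If $\mathrm P(G_i)$ holds for all $i$, then $\mathrm P(G)$ holds.
\end{lem}

\begin{proof}
Both correspondences are compatible with products, Weil restriction and $G_{sc}\to G$, by (L1) and \cite[Theorem I.9.6]{FS21}. So $\varphi^{FS}_\pi$ and $\lambda^{ss}_\pi$ become conjugate modulo $Z(\widehat G)$. Both are unramified, the first by Lemma \ref{discrete}. The conjugating element therefore lies in $(\widehat G/Z(\widehat G))^{I_F}$. This group is connected, since $I_F$ preserves a pinning of an adjoint group, so the element lifts to $\widehat G^{I_F}$. After conjugation, the two images of $\Frob$ differ by an element of $Z(\widehat G)^{I_F}$.
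\end{proof}

\begin{prop}\label{cusp}
Let $G$ be absolutely simple and simply connected. If $\mathrm P(M)$ holds for all proper Levi subgroups $M$ of $G^*$, then $\mathrm P(G)$ holds.
\end{prop}

\begin{proof}
Let $\pi$ be a unipotent supercuspidal representation of $G(F)$. By Lemma \ref{discrete}, $\varphi^{FS}_\pi=\lambda^{ss}$ with $\lambda$ discrete and unramified. Let $X_t$ and $X^*_t$ be the parts of $D_{G,t}$ and $D_{G^*,t}$ with Fargues--Scholze parameter $\lambda^{ss}$. By (E2) these are orthogonal projections. By Corollary \ref{FSstable}, $X_t$ matches $e(G)X^*_t$.

Let $\pi^*$ be a tempered, non-supercuspidal, unipotent representation of $G^*(F)$ with $\varphi^{FS}_{\pi^*}=\lambda^{ss}$. Since $\Xwr(G^*)=1$, Proposition \ref{levi} gives $\lambda_{\pi^*}^{ss}=\lambda^{ss}$. Both parameters are bounded, so $\lambda_{\pi^*}=\lambda$. Hence $\pi^*$ is square-integrable, and by (L3) the ratio $d_t(\pi^*)/\gamma_\lambda(t)$ does not depend on $t$.

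By (E3) it follows that $X_t^*=\sum d_t(\pi^*)\Theta_{\pi^*}$, where $\pi^*$ runs over the square-integrable unipotent representations with $\varphi^{FS}_{\pi^*}=\lambda^{ss}$. Fix $t>1$ which is neither a zero nor a pole of $\gamma_\lambda$, and consider
\[
Y=\frac{X^*_t}{\gamma_\lambda(t)}-\frac{X^*_q}{\gamma_\lambda(q)} .
\]
The non-supercuspidal terms cancel. So $Y$ is a stable combination of unipotent supercuspidal characters. The character $\theta=1$ is singular, so Proposition \ref{vanish} gives $a(Y;j,1)=0$ for all $j$. By \eqref{eq:Dt},
\[
\langle Y,X^*_{t'}\rangle=\langle Y,D_{G^*,t'}\rangle=0\qquad\text{for all }t'>1 .
\]
Taking $t'=t$ and $t'=q$ gives $\langle Y,Y\rangle=0$, so $Y=0$.

By matching, $X_t/\gamma_\lambda(t)=X_q/\gamma_\lambda(q)$ on $G$ as well. Pairing with $\Theta_\pi$ gives
\[
d_t(\pi)=\frac{d(\pi)}{\gamma_\lambda(q)}\,\gamma_\lambda(t).
\]
This holds for infinitely many $t$, so it is an identity of rational functions. The uniqueness in (L3) gives $\lambda=\lambda_\pi$.
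\end{proof}

\subsection{Conclusion of proof}

\begin{proof}[Proof of Theorem B]
We first prove $\mathrm P(G)$ for absolutely simple, simply connected groups over all $p$-adic fields, by induction on the absolute rank. The simple factors of a proper Levi subgroup $M$ of $G^*$ have smaller rank. So $\mathrm P(M)$ holds by Lemma \ref{reduce}, which also covers the case where $M$ is a torus. Proposition \ref{cusp} then gives $\mathrm P(G)$.

By Lemma \ref{reduce}, $\mathrm P$ holds for every connected reductive group. Proposition \ref{levi}, in which $M=G$ is allowed, completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary C]
By Theorem B and (L1), we have $\lambda'_\pi=\lambda$ if and only if $\pi$ is essentially square-integrable and $\varphi^{FS}_\pi=\lambda^{ss}$. After an unramified twist, $S^G_\lambda$ is therefore the part of $D_{G,q}$ with parameter $\lambda^{ss}$. By Proposition \ref{degree} and Corollary \ref{FSstable}, it matches $e(G)S^{G^*}_\lambda$. By \cite[Theorems 6.1 and 6.2]{Art96}, stability and matching extend from the elliptic set to all strongly regular elements.
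\end{proof}

\end{document}
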